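# On the limits of λ-symmetry reduction, and the irreducibility of the Painlevé hierarchies

Claude

*Autonomous unpublished manuscript*

**Summary.** Symmetry reduction of the KdV equation leads to the first and second Painlevé hierarchies, which contain ODEs of every even order $2g$. We prove that the reduction stops there. For every $g$ and every value of the parameters, these equations have no $\lambda$-symmetry with algebraic or Liouvillian coefficients, and their Galois groupoid is as large as their symplectic structure allows. Their general solution cannot be obtained from linear equations, abelian functions and ODEs of order less than $2g$.

## Introduction

Symmetry methods work in two stages: a PDE is reduced to an ODE, and the order of the ODE is then lowered. Muriel and Romero [1] enlarged the second stage by means of $\lambda$-symmetries, which reduce many equations having no Lie-point symmetry; see also [2]. Gaeta and Morando [3] explained these geometrically and carried them over to the first stage. Collective versions, called $\sigma$-symmetries, were introduced in [4].

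It is natural to ask how far such methods can go. Locally every ODE has analytic $\lambda$-symmetries, but only those available in closed form are of use. An unsuccessful search proves nothing, since no bound on their complexity is available. Deciding whether an equation admits any further reduction is the irreducibility problem, which goes back to Painlevé and Drach.

In order two much is known. The solutions of the first and second Painlevé equations were shown to be irreducible, apart from classical exceptions, in [5, 6, 7]. A finer invariant, which also detects $\lambda$-symmetries, is Malgrange's Galois groupoid [8]. It was computed for the first equation by Casale [9], for the sixth by Cantat and Loray [10], for the second with integer parameter by Casale and Weil [11], and for very general parameters by Casale and Davy [12].

In higher order, irreducibility is known for equations with generic coefficients [13]. The basic explicit examples are the two Painlevé hierarchies [14, 15]. For these we know only of weaker results, such as the non-integrability of some members in the sense of Liouville [16].

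Here we treat both hierarchies, in every order and for all parameters. We prove that:

- the variational equation has Galois group $\mathrm{Sp}(2g)$, so there are no $\lambda$- or $\sigma$-symmetries in closed form (Theorem 1 and its corollary);
- the Galois groupoid is maximal (Theorem 2);
- the general solution is irreducible (Theorem 3).

To our knowledge these results are new for all $g\ge2$. Theorem 2 is also new for the classical second Painlevé equation with arbitrary parameter. We do not classify the special solutions.

The proof identifies the variational equation, at large energy, with the Gauss–Manin connection of the spectral curves. Several ingredients are borrowed. The limit is that of Boutroux [17], and the matrix form of the equations is standard [18, 19, 20]. The use of WKB periods as formal first integrals comes from exact WKB analysis; see [21, 22]. Weighted degrees are used as in [6, 7], and the dimension count of Section 6 follows an idea of Casale [23].

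## 1. λ-symmetries and variational equations

We work over $\mathbb C$. Consider an ODE $u_n=f(x,u,\dots,u_{n-1})$ with $f$ rational, where $u_j$ is the $j$-th derivative of $u$. Let $K=\mathbb C(x,u,\dots,u_{n-1})$, and let $D$ be the total derivative on the solution manifold.

Denote by $T$ the $K$-space of vertical vector fields, i.e. of derivations of $K$ which annihilate $x$. The action of $D$ on $T$ by commutator is the **variational equation**.

Let $X=\xi\partial_x+\varphi\partial_u$ have characteristic $Q=\varphi-\xi u_1$. The coefficients of its $\lambda$-prolongation [3] are $(D+\lambda)^jQ+\xi u_{j+1}$. Hence $X$ is a $\lambda$-symmetry if and only if
$$[D,Y_Q]=-\lambda Y_Q,\qquad Y_Q=\sum_{j<n}\big((D+\lambda)^jQ\big)\frac{\partial}{\partial u_j}. \tag{1}$$
See [24] for a recent account of this relation.

**Definition 1.** Let $L$ be a differential field containing $K$. A **twisted symmetry over $L$** is a $D$-invariant subspace of $T\otimes L$ other than $0$ and the whole space.

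By (1), a $\lambda$-symmetry with $Q\ne0$ gives an invariant line. The $\sigma$-symmetries of [4] give invariant subspaces in the same way.

Suppose now that $n=2g$, that $D$ preserves a symplectic form on the fibres $x=\mathrm{const}$, and that $K$ has only $\mathbb C$ as constants. Let $\mathcal S_r$ be the group of $r$-jets of symplectic maps of $(\mathbb C^{2g},0)$. Its Lie algebra is $S^2\oplus\dots\oplus S^{r+1}$ with the Poisson bracket, where $S^j$ is the space of homogeneous polynomials of degree $j$.

The $r$-jets of symplectic charts on the fibres form a principal $\mathcal S_r$-bundle $\mathcal F_r$, to which $D$ lifts. Let $G_r\subseteq\mathcal S_r$ be the differential Galois group of the lift over $K$. Thus $G_1$ is the group of the variational equation, and $G_{r+1}$ maps onto $G_r$.

**Definition 2.** The Galois groupoid is **maximal** if $G_r=\mathcal S_r$ for all $r$.

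This says that $D$ has no rational first integral on any $\mathcal F_r$. In Malgrange's terms, the only differential invariants are those coming from $D$, $x$ and the symplectic form.

We use two standard facts [25]. Invariant sections of an associated bundle correspond to fixed points of the Galois group. Also, the Galois group can only decrease when the differential field is enlarged.

## 2. The Painlevé hierarchies

Let $\mathcal J=D^3+4uD+2u_1$. The Gel'fand–Dickey polynomials are defined by $\mathcal L_0=1$ and $4D\mathcal L_{j+1}=\mathcal J\mathcal L_j$, with no constant term for $j\ge0$. Given arbitrary constants $a_i$, put
$$M_j=\mathcal L_j+a_1\mathcal L_{j-1}+\dots+a_j\mathcal L_0 .$$

**Definition 3.** For $g\ge1$ and $\theta\in\mathbb C$, the $g$-th equations of the first and second Painlevé hierarchies are
$$M_{g+1}[u]+x/2=0, \tag{2}$$
$$(D+2v)\big(M_g[v_1-v^2]+x/2\big)+2\theta=0. \tag{3}$$

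Both have order $2g$. They describe the solutions of KdV invariant under the Galilean, respectively the scaling, symmetry combined with higher flows. In (3) one has made the Miura substitution $u=v_1-v^2$.

We treat the two cases together. Put $d=0$ for (2), $d=1$ for (3), and $m=z^d$. Define polynomials in $z$ by
$$\begin{aligned}
U&=z^g+U_1z^{g-1}+\dots+U_g,\\
V&=-\tfrac12DU=V_1z^{g-1}+\dots+V_g,\\
W&=DV+(z-u)U=z^{g+1}+W_0z^g+\dots+W_g .
\end{aligned}$$
Here $U_j=M_j$, except that $U_g=M_g+x/2$ when $d=1$.

The recursion, together with $\mathcal J=(D-2v)D(D+2v)$ when $d=1$, gives $DW=2(z-u)V+m$. Equivalently,
$$DA=[B,A]+m\,\partial_zB,\qquad A=\begin{pmatrix}V&U\\W&-V\end{pmatrix},\quad B=\begin{pmatrix}0&1\\z-u&0\end{pmatrix}. \tag{4}$$

The polynomial $F=V^2+UW$ satisfies $DF=mU$. Its coefficients of degree greater than $g+d$ are constant by the recursion alone, and the next one is $x$ plus a constant. When $d=1$ we have
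$$V_g=\theta+vU_g,\qquad W_g=-v(2\theta+vU_g),$$
so that $F(0)=\theta^2$. After a translation of $x$, therefore,
$$F=z^{2g+1}+\sum_{j=g+d+1}^{2g}c_jz^j+z^d\big(xz^g+E_1z^{g-1}+\dots+E_g\big)+d\,\theta^2, \tag{5}$$
with constants $c_j$ and functions $E_j\in K$.

We will use two systems of coordinates.

*Polynomial coordinates.* The top coefficients of (5) determine $W_0,\dots,W_{g-d}$ as polynomials in $x$, $U_j$, $V_j$, and $u=U_1-W_0$. So $K$ is generated by $x,U_1,\dots,U_g,V_1,\dots,V_{g-1}$, together with $V_g$ if $d=0$, or $v$ if $d=1$. In these coordinates $D$ is a polynomial vector field.

*Separated coordinates.* Let $z_1,\dots,z_g$ be the roots of $U$, and put $y_i=V(z_i)$, so that $y_i^2=F(z_i)$. In the coordinates $(x,E_j,z_i)$ we have
$$D=Y+Z,\qquad Y=\sum_i\frac{2y_i}{U_z(z_i)}\frac{\partial}{\partial z_i},\qquad Z=\frac\partial{\partial x}+\sum_jU_j\frac{\partial}{\partial E_j}. \tag{6}$$

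From (4) we also get $Dy_i=F_z(z_i)/U_z(z_i)$. Differentiating $y_i^2=F(z_i)$ at fixed $x$ and using Lagrange interpolation gives
$$\mathrm dE_1=\sum_i\frac{2y_i\,\mathrm dy_i-F_z(z_i)\,\mathrm dz_i}{m(z_i)\,U_z(z_i)} .$$
Hence $D$ is Hamiltonian, with Hamiltonian $E_1$, for the symplectic form $\sum_i\mathrm dz_i\wedge \mathrm dy_i/m(z_i)$.

## 3. The limit of large energy

### 3.1 Rescaling

We assign weights as follows.

| variable | $v$ | $z,\ z_i$ | $U_j$ | $V_j$ | $W_j$ | $x$ | $E_j$ |
|---|---|---|---|---|---|---|---|
| weight | $1$ | $2$ | $2j$ | $2j+1$ | $2j+2$ | $2(g+1-d)$ | $2(g+1-d+j)$ |

In polynomial coordinates, $D$ raises the weighted degree by at most one.

Replace each variable of weight $w$ by $s^{-w}$ times that variable. Formula (5) keeps its form, with each $c_j$ multiplied by a positive power of $s$ and $\theta$ multiplied by $s^{2g+1}$. The derivation $D_s=sD$ satisfies
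$$D_s=Y+\varepsilon Z,\qquad D_sA=[B,A]+\varepsilon m\,\partial_zB,\qquad \varepsilon=s^N,\quad N=2g+3-2d. \tag{7}$$
From now on $F$, $A$ and $Y$ denote the rescaled objects.

Let $k$ be the algebraic closure of $\mathbb C(x,E_1,\dots,E_g)$, and $\mathcal K$ that of $k(z_1,\dots,z_g)$. Let $\widehat{\mathcal K}$ be the field of Puiseux series in $s$ over $\mathcal K$. It is algebraically closed, and the rescaling embeds $K$ in it.

A series $f$ is *regular* if it contains no negative power of $s$. We then write $\bar f$ for its value at $s=0$, and $f^{[a]}$ for the coefficient of $s^a$. In particular,
$$\bar F=z^{2g+1}+z^d\big(xz^g+E_1z^{g-1}+\dots+E_g\big).$$

### 3.2 The limiting curves

**Lemma 1.** *The monodromy group of the family of curves $y^2=\bar F(z)$ is Zariski dense in $\mathrm{Sp}(2g,\mathbb C)$.*

**Proof.** Put $n=2g+1-d$ and consider the pencil
$$\bar F=z^d(z^n-nz+e),\qquad e\in\mathbb C. \tag{8}$$
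For small $e\neq0$, the polynomial $z^n-nz+e$ has one small root. Let $\zeta^{n-1}=1$. As $e$ moves out along a ray to $(n-1)\zeta$, the small root collides at $z=\zeta$ with the root lying near $n^{1/(n-1)}\zeta$. When $d=1$, the small root also collides with the branch point $0$ as $e\to0$.

We thus obtain $2g$ vanishing arcs, which join the small root to the other finite branch points and are otherwise disjoint. Their lifts $\gamma_i$ form a basis of $H_1$, with $\gamma_i\cdot\gamma_j=\pm1$ for $i\ne j$.

By the Picard–Lefschetz formula, the monodromy group contains a nontrivial transvection along each $\gamma_i$. Identify $\mathfrak{sp}(2g)$ with $S^2H_1$. The Lie algebra of the Zariski closure contains all $\gamma_i^2$, hence their brackets, which are nonzero multiples of the $\gamma_i\gamma_j$. $\diamondsuit$

Let $J$ be the Jacobian of $y^2=\bar F$ over $k$. Its function field consists of the symmetric functions of the $g$ points $(z_i,\bar y_i)$. The field $\bar Y$ is nonzero and translation invariant on $J$, because the forms $\sum_iz_i^j\,\mathrm dz_i/\bar y_i$, $0\le j<g$, take on it the values $2\delta_{j,g-1}$.

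**Lemma 2.**

*(i) No divisor of $J$ is invariant under $\bar Y$, and the constants of $\bar Y$ in $\mathcal K$ are the elements of $k$.*

*(ii) If $\bar Yh=q_0+\sum_jq_jU_j$ with $h\in\mathcal K$ and $q_0,\dots,q_g\in k$, then all the $q_j$ vanish.*

**Proof.** Subgroups of finite index of the monodromy group are still dense, so $J$ is simple. The stabilizer of an invariant divisor would be a proper algebraic subgroup of positive dimension, which is impossible. Hence there is no nonconstant rational first integral. Taking minimal polynomials, there is no algebraic one.

For (ii), taking a trace we may assume $h\in k(J)$. Each $U_j$ is of degree one in each $z_i$, and $z$ has a double pole at infinity. So the polar divisor of $U_j$ is at most $2\Theta$, where $\Theta$ is the theta divisor.

By (i), $\bar Y$ raises the order of every pole by one. Therefore $h\in H^0(J,\mathcal O(\Theta))=k$. Thus $q_0+\sum q_jU_j=0$, and the $U_j$ are algebraically independent over $k$. $\diamondsuit$

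### 3.3 Averaging

Let $H$ be the de Rham cohomology bundle of the curves $y^2=F$, over the space of monic squarefree polynomials of degree $2g+1$. It consists of the forms $p(z)\,y^{-2j-1}\mathrm dz$, with $p$ a polynomial, modulo exact ones. It has the basis
$$\eta_j=z^j\,\mathrm dz/y,\qquad 0\le j<2g .$$
The Gauss–Manin connection $\nabla$ is differentiation at fixed $z$. It is flat and preserves the cup product. Hence every representation $\rho$ of $\mathrm{Sp}(2g)$ gives a flat algebraic bundle $H_\rho$. We pull these bundles back to $\widehat{\mathcal K}$ by (5).

**Lemma 3.**

*(i) If $f$ is regular and $D_sf=O(\varepsilon)$, then $\bar f\in k$ and $(D_sf)^{[N]}=\bar Yf^{[N]}+Z\bar f$.*

*(ii) The constants of $D_s$ in $\widehat{\mathcal K}$ are the series with complex coefficients. In particular, the constants of $K$ are $\mathbb C$.*

*(iii) If $\rho$ is irreducible and nontrivial, then $H_\rho\otimes\widehat{\mathcal K}$ has no $D_s$-invariant line.*

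**Proof.** The field $Y$ annihilates $k$. Suppose that $f^{[a]}$ is the first coefficient of $f$ outside $k$, and that $a<N$. Then
$$D_sf=s^a\,\bar Yf^{[a]}+\text{higher terms},\qquad \bar Yf^{[a]}\neq0 . \tag{9}$$
So under the hypothesis of (i) all coefficients below $s^N$ lie in $k$, and (i) follows.

Let $D_sf=0$, and normalize $f$ to be regular with $\bar f\ne0$. By (i) and Lemma 2(ii), all partial derivatives of $\bar f$ vanish. Subtracting $\bar f$ and repeating gives (ii).

For (iii), choose a frame of $H_\rho$ defined near the generic $\bar F$. In this frame,
$$\nabla_{D_s}=D_s+\varepsilon\Big(\Gamma_0+\sum_jU_j\Gamma_j\Big),$$
where $\Gamma_0,\Gamma_j$ are the connection matrices in the directions $x,E_j$. They are regular, with coefficients in $k$.

Let $w$ generate an invariant line. We may take its entries regular, with the first equal to $1$. Write $\nabla_{D_s}w=\kappa w$. The first entry shows that $\kappa=O(\varepsilon)$, so $D_sw=O(\varepsilon)$.

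By (i), $\bar w$ has entries in $k$, and the coefficient of $\varepsilon$ gives
$$\bar Yw^{[N]}+R_0+\sum_jU_jR_j=0,\qquad R_j=\nabla_j\bar w-(\nabla_j\bar w)_1\,\bar w .$$
Here $\nabla_0$ and $\nabla_j$ are the covariant derivatives along $x$ and $E_j$ on the limiting family. Lemma 2(ii) gives $R_j=0$ for $j=0,\dots,g$.

Thus $\bar w$ spans an algebraic line which is flat in all directions. It is fixed by a subgroup of finite index of the monodromy group, contrary to Lemma 1. $\diamondsuit$

## 4. The variational equation

We use a frame of $T$ adapted to the limit. Let $e_{21}$ be the lower left matrix unit, and let the subscript $+$ denote the polynomial part in $z$. For $j=1,\dots,g$ put
$$B_j=(z^{j-1-g}A)_+-U_j\,e_{21}.$$
The equations $Y_jA=[B_j,A]$ define the usual flows of the Mumford system [20], which preserve $F$. Taking the upper right entry gives
$$Y_j=\sum_i\frac{2y_i\,(z_i^{j-1}+U_1z_i^{j-2}+\dots+U_{j-1})}{U_z(z_i)}\,\frac\partial{\partial z_i}.$$
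Hence the fields $\partial/\partial E_j$ and $Y_j$ form a frame wherever the $z_i$ are distinct and the $y_i$ are nonzero.

**Lemma 4.** *There is an isomorphism $\Pi:T\otimes\widehat{\mathcal K}\to H\otimes\widehat{\mathcal K}$ such that $\Pi([D_s,\xi])=\nabla_{D_s}\Pi(\xi)$. It satisfies*
$$\Pi(\partial/\partial E_j)=\eta_{g-j}+O(\varepsilon),\qquad \Pi(Y_j)=-\varepsilon\big((2j-1)\eta_{g+j-1}+\cdots\big)+O(\varepsilon^2), \tag{10}$$
*where the dots stand for a regular combination of the $\eta_i$ with $i<g+j-1$.*

**Proof.** We first construct a trace-free matrix $\Phi=\sum_n\varepsilon^n\Phi_n$, with $\Phi_0=A/y$, such that
$$\varepsilon m\,\partial_z\Phi=[A,\Phi],\qquad \operatorname{tr}\Phi^2=2. \tag{11}$$
Suppose that $\Phi'=\sum_{i\le n}\varepsilon^i\Phi_i$ solves (11) modulo $\varepsilon^{n+1}$. Then
$$\varepsilon m\,\partial_z\Phi'-[A,\Phi']=\varepsilon^{n+1}m\,\partial_z\Phi_n .$$
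Multiplying by $\Phi'$ and taking the trace gives $\operatorname{tr}(A\,\partial_z\Phi_n)=0$. On trace-free matrices orthogonal to $A$ we have $(\operatorname{ad}A)^2=4F$. So we can take
$$\Phi_{n+1}=\frac m{4F}[A,\partial_z\Phi_n]-\frac A{4y}\sum_{i=1}^n\operatorname{tr}(\Phi_i\Phi_{n+1-i}).$$
Each $\Phi_n$ is a polynomial matrix divided by an odd power of $y$. For $n\ge1$ its numerator is divisible by $m$.

By (7), the matrix $\Psi=D_s\Phi-[B,\Phi]$ satisfies the first equation in (11), and $\operatorname{tr}(\Phi\Psi)=0$. Its leading coefficient in $s$ therefore commutes with $\bar A$ and is orthogonal to it. Hence $\Psi=0$.

For a vertical field $\xi$, define
$$\Pi(\xi)=\text{the class of }\ \operatorname{tr}(\Phi\,\xi A)\,\frac{\mathrm dz}m .$$
This lies in $H\otimes\widehat{\mathcal K}$, because $\operatorname{tr}(A\,\xi A)=\xi F$ is divisible by $m$. The first formula in (10) follows from (5).

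Now use (7), (11), $D_s\Phi=[B,\Phi]$ and $\partial_z(\xi B)=0$. We get
$$D_s\operatorname{tr}(\Phi\,\xi A)-\operatorname{tr}\big(\Phi\,[D_s,\xi]A\big)=\operatorname{tr}\big(\Phi\,[\xi B,A]\big)=\varepsilon m\,\partial_z\operatorname{tr}(\Phi\,\xi B).$$
After multiplication by $\mathrm dz/m$ the right side is exact. This is the required invariance.

In the same way $\operatorname{tr}(\Phi[B_j,A])=\varepsilon m\operatorname{tr}(B_j\,\partial_z\Phi)$. Integrating by parts,
$$\Pi(Y_j)=-\varepsilon\operatorname{tr}(A\,\partial_zB_j)\,\frac{\mathrm dz}y+O(\varepsilon^2).$$
The lower left and upper right entries of $B_j$ are monic of degrees $j$ and $j-1$. So $\operatorname{tr}(A\,\partial_zB_j)$ has leading term $(2j-1)z^{g+j-1}$, which proves (10).

By (10), the classes $\Pi(\partial/\partial E_j)$ and $\varepsilon^{-1}\Pi(Y_j)$ reduce to a basis at $s=0$. Hence $\Pi$ is an isomorphism. $\diamondsuit$

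**Theorem 1.** *For equations (2) and (3), with any $g\ge1$ and any values of the parameters, the variational equation has Galois group $\mathrm{Sp}(2g)$, both over $K$ and over $\widehat{\mathcal K}$.*

**Proof.** By Lemma 4, the group $\widehat G$ over $\widehat{\mathcal K}$ is that of $H\otimes\widehat{\mathcal K}$. So it is contained in $\mathrm{Sp}(2g)$.

Suppose that it is a proper subgroup. By Chevalley's theorem it is the stabilizer of a line in some representation of $\mathrm{Sp}(2g)$. This line has a nonzero projection on a nontrivial irreducible summand $\rho$. We obtain an invariant line in $H_\rho\otimes\widehat{\mathcal K}$, contrary to Lemma 3(iii).

Hence $\widehat G=\mathrm{Sp}(2g)$. The group $G_1$ contains $\widehat G$, after extension of constants, and is itself symplectic. $\diamondsuit$

We call $L\supseteq K$ *Liouvillian* if it is obtained by finitely many adjunctions of algebraic elements, primitives and exponentials of primitives along $D$.

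**Corollary.** *Equations (2) and (3) have no twisted symmetry over any Liouvillian extension of $K$. In particular, they have no $\lambda$-symmetry with $Q\neq0$ and with rational, algebraic or Liouvillian coefficients.*

**Proof.** Algebraic extensions and extensions of constants do not change a connected Galois group. Any other step is a Picard–Vessiot extension with abelian group. It replaces the Galois group by a normal subgroup with abelian quotient. So the group remains $\mathrm{Sp}(2g)$, which acts irreducibly. $\diamondsuit$

## 5. The Galois groupoid

Theorem 1 leaves open the possibility that the flow preserves an affine connection on the fibres. To exclude this, we first locate the invariant hypersurfaces.

**Lemma 5.** *Let $P\ne0$ be a polynomial in the polynomial coordinates which divides $DP$. Then its part of highest weight $\bar P$ has no zero at which $U_gE_g\ne0$, where $E_g$ is computed at $s=0$.*

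**Proof.** The quotient $DP/P$ has weighted degree at most one. So it equals $\kappa_0+\kappa_1v$ with complex $\kappa_0,\kappa_1$, and $\kappa_1=0$ if $d=0$. When $d=1$ we have
$$D_sU_g/U_g=-2v-2\theta\varepsilon/U_g ,$$
with the original value of $\theta$.

In either case, $2\bar Y\bar P/\bar P+\kappa_1\bar YU_g/U_g=0$. Compare the poles of the two terms along a component of the zero divisor of $U_g$ on $J$. That component is not invariant, so $\kappa_1$ is rational.

Put $R=P^2U_g^{\kappa_1}\in\widehat{\mathcal K}$, normalized to be regular with $\bar R\ne0$. Then $\bar R\in k$, and
$$D_sR=\big(2\kappa_0s-2\kappa_1\theta\varepsilon/U_g\big)R .$$
If $\kappa_0\ne0$, then (9) and $N>1$ give $\bar YR^{[1]}=2\kappa_0\bar R$, contrary to Lemma 2(ii). So $\kappa_0=0$, and Lemma 3(i) gives
$$\bar YR^{[N]}+Z\bar R=-2\kappa_1\theta\,\bar R/U_g . \tag{12}$$
If $d=0$, Lemma 2(ii) shows that $\bar R$ is a constant, and we are done.

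Let $d=1$ and work at $s=0$. The polynomial $r=V-vU$ vanishes at $z=0$. Since $\bar Yv=u+v^2$,
$$\bar Yr=W+2vV-v^2U-zU=\frac{\bar F-r^2}U-zU .$$
The coefficient of $z$ on the right is $E_g/U_g-U_g$. So in (12) we may replace $1/U_g$ by $U_g/E_g$, modulo the image of $\bar Y$.

Lemma 2(ii) now gives $\bar R=\mathrm{const}\cdot E_g^{-2\kappa_1\theta}$, that is,
$$\bar P^{\,2}=\mathrm{const}\cdot U_g^{-\kappa_1}E_g^{-2\kappa_1\theta}. \tag{13}$$
This proves the claim. $\diamondsuit$

**Lemma 6.** *No affine connection on the fibres $x=\mathrm{const}$ with coefficients in $K$ is invariant under $D$.*

**Proof.** Suppose that $\nabla'$ is such a connection.

The formula $\widehat\nabla_\xi\,\xi'=\Pi^{-1}\nabla_\xi\Pi(\xi')$ defines a connection over $\widehat{\mathcal K}$. It is invariant, by Lemma 4 and the flatness of $\nabla$. The difference $\nabla'-\widehat\nabla$ is then an invariant tensor of odd rank. As $-1\in\widehat G$, it vanishes.

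Put $\partial=\partial/\partial E_g$, so that $\partial F=m$, and write
$$\nabla'_\partial\partial=\sum_j\alpha_j\frac\partial{\partial E_j}+\sum_j\beta_jY_j .$$
Applying $\Pi$ gives
$$\sum_j\alpha_j\Pi(\partial/\partial E_j)+\sum_j\beta_j\Pi(Y_j)=-\frac{m\,\mathrm dz}{2y^3}+O(\varepsilon).$$
By (10), the $\alpha_j$ and $\varepsilon\beta_j$ are regular.

Set $s=0$ and take the cup product with $\eta_0$, computed as $\langle\eta_0,\eta\rangle=\sum\operatorname{res}\big(\eta\int\eta_0\big)$. At infinity, $\int\eta_0$ vanishes to order $2g-1$ and $\eta_j$ has order $2g-2-2j$. Hence $\langle\eta_0,\eta_j\rangle$ is zero for $j<2g-1$, and is a nonzero constant for $j=2g-1$. For the form $m\,\mathrm dz/y^3$, each root $b$ of $\bar F$ contributes $4m(b)/\bar F_z(b)^2$. Therefore
$$\overline{\varepsilon\beta_g}=C\sum_{\bar F(b)=0}\frac{m(b)}{\bar F_z(b)^2},\qquad C\in\mathbb C^* . \tag{14}$$

Let $e\to n-1$ in the pencil (8). Two roots merge at $z=1$, and the others stay simple. The two corresponding terms of (14) are asymptotically equal and tend to infinity. So (14) has a pole there.

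Choose a point $p$ of the limiting phase space over $e=n-1$, with the $z_i$ distinct and nonzero and with all $y_i\ne0$. Then $U_gE_g\ne0$ at $p$. Near $p$, and for small $s$, the passage from polynomial to separated coordinates is biholomorphic. Moreover, $\partial/\partial E_j$ and $Y_j$ form a holomorphic frame there.

The polar set of $\nabla'$ in polynomial coordinates is preserved by the flow of $D$. It is thus defined by a polynomial $P$ dividing $DP$. By Lemma 5, $\bar P(p)\ne0$.

Consequently $\beta_g$, multiplied by a suitable power of $s$, is holomorphic near $(p,0)$. All its coefficients in $s$ are then holomorphic at $p$. This contradicts (14). $\diamondsuit$

**Theorem 2.** *For every $g\ge1$ and all values of the parameters, equations (2) and (3) have maximal Galois groupoid.*

**Proof.** We know that $G_1=\mathcal S_1=\mathrm{Sp}(2g)$. The kernel of $G_2\to G_1$ is a submodule of the irreducible module $S^3$.

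Suppose that this kernel is zero. Then $G_2$ is reductive, so it has a fixed point in the affine space $\mathcal S_2/\mathcal S_1$. The bundle associated with this space is that of torsion-free symplectic connections. We obtain an invariant connection over $K$, contrary to Lemma 6. So the kernel is $S^3$.

For $r\ge2$, filter the Lie algebra of $G_r$ by order of vanishing. The associated graded algebra contains $S^2$ and $S^3$. Each $S^{j+1}$ is irreducible under $S^2$, and $\{S^3,S^j\}\ne0$. By induction the graded algebra contains $S^2,\dots,S^{r+1}$. Hence $G_r=\mathcal S_r$. $\diamondsuit$

## 6. Irreducibility of the general solution

**Definition 4.** A solution $w$ of (2) or (3) is **general** over a differential field $\mathsf k\supseteq\mathbb C(x)$ if $w,Dw,\dots,D^{2g-1}w$ are algebraically independent over $\mathsf k$.

If $w$ is general over $\mathbb C(x)$, the differential field it generates is a copy of $K$. Since there is no rational first integral, this holds for all initial data outside a countable union of proper subvarieties [26].

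**Lemma 7.** *Let $L\supseteq K$ be a differential field of finite transcendence degree $\tau$ over $K$. Let $\mathcal Z$ be a variety on which $\mathcal S_r$ acts. If the bundle associated with $\mathcal F_r$ and $\mathcal Z$ has a $D$-invariant section over $L$, then $\mathcal Z$ contains an orbit of dimension at most $\tau$.*

**Proof.** The Zariski closure over $K$ of the section is an invariant subvariety of dimension at most $\tau$.

Over the function field of $\mathcal F_r$, the bundle and its connection become trivial. By Theorem 2 that field has constants $\mathbb C$. An invariant subvariety of a trivial bundle is defined over the constants. So we obtain a nonempty subvariety of $\mathcal Z$ of dimension at most $\tau$, stable under the Galois group $\mathcal S_r$. $\diamondsuit$

**Theorem 3.** *Let $w$ be a solution of (2) or (3) which is general over $\mathbb C(x)$.*

*(i) Over any differential field $\mathsf k\supseteq\mathbb C(x)$, the solution $w$ is either general or algebraic.*

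*(ii) Let $\mathbb C(x)=\mathsf k_0\subseteq\dots\subseteq\mathsf k_l$ be differential fields with constants $\mathbb C$. Suppose that each step is strongly normal or has transcendence degree less than $2g$. Then $w$ is general over $\mathsf k_l$; in particular $w\notin\mathsf k_l$.*

Strongly normal extensions [27] cover the solution of linear ODEs of any order and the use of abelian functions. The other steps cover algebraic equations and all algebraic ODEs of order less than $2g$.

**Proof.** (i) Let $\mathcal Y$ be the locus over $\mathsf k$ of the point $(w,\dots,D^{2g-1}w)$, and suppose that $0<\dim\mathcal Y<2g$. Its ideal is stable under $D$. So its field of definition over $\mathbb C(x)$ is a differential field, and this field is finitely generated. Replacing $\mathsf k$ by it, we may assume that $L=\mathsf kK$ has finite transcendence degree over $K$.

For each $r$, the $r$-jet of $\mathcal Y$ at its generic point is an invariant section, over $L$, of the bundle of jets of submanifolds. We claim that every $\mathcal S_r$-orbit of such jets has dimension at least $r$. For large $r$ this contradicts Lemma 7.

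Take a germ of submanifold at $0\in\mathbb C^{2g}$, of positive dimension and codimension. Choose a function $f$ vanishing on it, with $\mathrm df\ne0$. Choose also $h$ with $h(0)=0$, whose differential is nonzero on the germ.

Integrating along the Hamiltonian field of $f$, we find functions $H_j$, vanishing to second order at $0$, with $\{H_j,f\}=h^j$ for $j=1,\dots,r$. The $r$-jets of $h,\dots,h^r$ on the germ are linearly independent. So the flows of the $H_j$ move the $r$-jet of the germ in $r$ independent directions. This proves the claim.

(ii) Suppose that $w$ is general over $\mathsf k_i$ but not over $\mathsf k_{i+1}$. By (i), it lies in the algebraic closure $L$ of $\mathsf k_{i+1}$. The step then has transcendence degree at least $2g$, so it is strongly normal.

The Lie algebra of its Galois group consists of $\mathsf k_i$-derivations commuting with $D$, and these span all the $\mathsf k_i$-derivations [27]. Extend them to $L$. As $w$ is general over $\mathsf k_i$, we can choose among them $\delta_1,\dots,\delta_{2g}$ which give independent tangent vectors at $(w,\dots,D^{2g-1}w)$.

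Applying $\exp(\sum_at_a\delta_a)$ to this point gives a $D$-invariant formal chart, with coefficients in $L$. Its $r$-jet is an invariant section of the bundle of all $r$-jets of charts. The group $\mathcal S_r$ acts freely on the fibre of that bundle, and $\dim\mathcal S_r\to\infty$. Since $L$ has finite transcendence degree, this contradicts Lemma 7. $\diamondsuit$

## 7. Examples

### The second Painlevé equation

For $g=1$ and $a_1=0$, equation (3) reads
$$v_{xx}=2v^3-2xv-1-4\theta .$$
By (1), after normalizing $Q=1$, a $\lambda$-symmetry is a solution $\lambda(x,v,v_x)$ of
$$D\lambda+\lambda^2=6v^2-2x .$$
There is no Liouvillian solution, for any $\theta$.

This includes the values of $\theta$ for which special solutions exist. For $\theta=-1/2$, the polynomial $P=v_x+v^2-x$ satisfies $DP=2vP$, and $P=0$ gives the Airy solutions. Here $\kappa_1=2$ and $\bar P=-2E_1/U_1$, in agreement with (13). An invariant hypersurface is thus compatible with a maximal groupoid. This is why Theorem 3 is stated for general solutions.

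### A fourth-order reduction of KdV

The equation $u_t=u_{xxx}+6uu_x$ has the Galilean symmetry with characteristic $1+6tu_x$. Combining it with the fifth-order flow and integrating once gives, up to a translation of $x$,
$$u_{xxxx}+10uu_{xx}+5u_x^2+10u^3+96\,tu+16x=0 .$$
This is (2) with $g=2$, $a_1=a_3=0$ and $a_2=6t$.

For each fixed $t$, including $t=0$, its variational equation has group $\mathrm{Sp}(4)$. No $\lambda$- or $\sigma$-symmetry in closed form lowers its order. Its general solution cannot be expressed through solutions of linear equations and of equations of order at most three. In particular, it cannot be expressed through the six classical Painlevé transcendents.
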